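\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Hi}{\mathrm{Hi}}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Floquet instability of oscillatory channel flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the laminar flow produced in a plane channel with no-slip walls by a sinusoidal pressure gradient of zero mean. We prove that, for every sufficiently small viscosity $\nu$, this flow has a Floquet multiplier outside the unit disc whenever the frequency is low enough. The wavenumber is of order $\nu^{1/7}$ and the growth rate is of order $\nu^{3/7}$. The result extends to every analytic waveform with simple zeros, and we compute the leading term of the growth rate. The obstacle is flow reversal, near which the Tollmien--Schlichting mode is no longer the least stable mode. We move the period into the complex time plane, along a curve on which this mode dominates throughout. Dominance is proved by matching a slow and a fast Orr--Sommerfeld mode at complex Reynolds number, and by counting the roots of the limiting Airy dispersion relation.
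\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
Let an incompressible viscous fluid fill the channel $(x,y)\in\mathbb R\times[-1,1]$, and let it be driven by a spatially uniform, time-periodic pressure gradient:
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\pa_tU+U\cdot\nabla U-\nu\Delta U+\nabla P=2\nu f(\nu\omega t)\,e_1,\\
\nabla\cdot U=0,\qquad U(t,x,\pm1)=0 .
\end{array}\right.
\end{equation}
Here $f$ is real and $2\pi$-periodic, $1/\nu$ is the Reynolds number, and $\omega^{1/2}$ is the Womersley number. Put $\tau=\nu\omega t$. The laminar flow is $U=(V(\tau,y),0)$, where $V$ is the unique $2\pi$-periodic solution of
\begin{equation}\label{laminar}
\omega\pa_\tau V=\pa_y^2V+2f(\tau),\qquad V(\tau,\pm1)=0 .
\end{equation}
The choice $f=1$ gives the Poiseuille profile $u_p=1-y^2$. The choice $f=\cos\tau$ gives the classical \emph{oscillatory channel flow}
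\[
V=\Re\left[\frac{2e^{i\tau}}{i\omega}\left(1-\frac{\cosh(\sqrt{i\omega}\,y)}{\cosh\sqrt{i\omega}}\right)\right].
\]
It has zero mean at every point and changes direction twice per period. Seen from a frame that oscillates in $x$, it is the flow between two walls sliding sinusoidally in phase, with no body force.

Let $\alpha>0$ and $\Delta_\alpha=\pa_y^2-\alpha^2$. A small disturbance with stream function $\phi(\tau,y)e^{i\alpha x}$ obeys
\begin{equation}\label{lin}
\omega\pa_\tau\Delta_\alpha\phi=\Delta_\alpha^2\phi-\frac{i\alpha}{\nu}\big(V\Delta_\alpha\phi-\pa_y^2V\,\phi\big),\qquad \phi=\pa_y\phi=0\ \text{ at }y=\pm1 .
\end{equation}
The period map of \eqref{lin} is compact on the even functions in $H^1_0(-1,1)$. Its nonzero eigenvalues are the \emph{Floquet multipliers}. We write $\mathbf r$ for its spectral radius, and
\[
\mu(\nu,\alpha,\omega)=\frac{\nu\omega}{2\pi}\log\mathbf r
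\]
for the corresponding growth rate in the time $t$. If $\mu>0$, there is a disturbance that is multiplied by a fixed factor of modulus greater than one in every period. Our purpose is to show that this happens.

\subsection{Background}
Whether a purely oscillatory parallel flow along flat rigid walls can be linearly unstable is a classical question; see the review of Davis \cite{Davis}. The instantaneous profiles may be unstable, but a disturbance that grows in one part of the cycle may lose its gain in another. The Floquet computations of von Kerczek--Davis \cite{KD}, Hall \cite{Hall78} and Akhavan--Kamm--Shapiro \cite{AKS} found only decay. Growing Floquet modes were found numerically by Blennerhassett--Bassom, first for the Stokes layer in a half-space \cite{BB02} and then in a channel \cite{BB06}. The relation between instantaneous and Floquet modes was examined by formal asymptotics in \cite{Cowley,Hall03}. Computations for flows with a nonzero mean can be found in \cite{GS,TBBD,PS}. We know of no earlier proof that the oscillatory channel flow is unstable, for any Reynolds number and any frequency.

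The steady case is much better understood. The Tollmien--Schlichting (T--S) instability of $u_p$ was described asymptotically by Heisenberg and Lin; see \cite{Lin}. It was proved by Grenier--Guo--Nguyen \cite{GGN}. Almog--Helffer \cite{AH} obtained resolvent bounds on both sides of the unstable band, and Walters--Bassom \cite{WB} gave a rigorous enclosure of the critical Reynolds number. The work closest to ours is that of Li--Wang--Zhang \cite{LWZ}. They reduce the eigenvalue problem to a matching condition between one slow and one fast mode. They then follow the T--S eigenvalue as a simple branch across both neutral curves, and deduce a Hopf bifurcation.

These results concern a frozen profile. By perturbation they extend to weak modulations of a steady flow, but they give no lower bound on a Floquet multiplier once the flow reverses.

\subsection{Main results}
\begin{theorem}\label{thm1}
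Let $f(\tau)=\cos\tau$. There are constants $K,c,\nu_0>0$ with the following property. For every $0<\nu<\nu_0$ there is $\omega_0(\nu)>0$ such that
\[
\mu\big(\nu,(K\nu)^{1/7},\omega\big)\ge c\,\nu^{3/7}\qquad\text{for all }0<\omega<\omega_0(\nu).
\]
In particular, the oscillatory channel flow is linearly unstable for these $\nu$ and $\omega$.
\end{theorem}

This is a special case of an asymptotic formula. Let $-a_1>-a_2>\cdots$ be the zeros of $\Ai'$, and set
\begin{equation}\label{Dk}
I(\xi)=\int_\xi^{+\infty}\Ai(z)\,dz,\qquad D_k(\xi)=\Ai'(\xi)-kI(\xi).
\end{equation}
We show in Lemma \ref{lem-root} that, for $k=\kappa e^{i\pi/6}$ with $\kappa\ge0$, the function $D_k$ has exactly one zero $\xi(\kappa)$ with $\Re\big(e^{i\pi/3}(\xi+a_1)\big)\ge0$. Define
\begin{equation}\label{g}
g(K)=(2K)^{2/3}\,\Re\Big(e^{i\pi/3}\,\xi\big(\tfrac2{15}(2K)^{1/3}\big)\Big),\qquad K\ge0 .
\end{equation}
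By the same lemma, $g$ is continuous, $g(0)=0$, and $g(K)/\sqrt{15K/2}\to1$ as $K\to\infty$.

\begin{theorem}\label{thm2}
Let $f$ be real analytic and $2\pi$-periodic, with $f^2+f'^2>0$ everywhere. There is $K_0=K_0(f)$ such that the following holds for each fixed $K\ge K_0$. The number
\[
\bar g=\frac1{2\pi}\int_0^{2\pi}g\big(K|f(\tau)|\big)\,d\tau
\]
is positive. For all sufficiently small $\nu$ the limit below exists, and
\[
\lim_{\omega\to0}\mu\big(\nu,(K\nu)^{1/7},\omega\big)=K^{-4/7}\nu^{3/7}\big(\bar g+o(1)\big)\qquad\text{as }\nu\to0 .
\]
\end{theorem}

\begin{remark}[Nonlinear instability]
Consider \eqref{NS} with period $2\pi/\alpha$ in $x$. Its period map is smooth near the laminar flow, in the domain of the power $3/4$ of the Stokes operator. A fixed point of a $C^2$ map of a Banach space is Lyapunov unstable if the derivative there has spectral radius greater than one \cite[Section 5.1]{Henry}. The flows in the two theorems are therefore nonlinearly unstable as well.
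\end{remark}

\begin{remark}[Range of validity]
We do not estimate $\omega_0(\nu)$. The theorems say nothing about large Womersley numbers, or about the half-space Stokes layer of \cite{BB02}.
\end{remark}

\subsection{Notations}
The letters $C$ and $c$ stand for positive constants whose values may change. We put $\langle\xi\rangle=1+|\xi|$. Fractional powers take their principal values. The operator $G$ is the inverse of $\Delta_\alpha$ with Dirichlet conditions at $y=\pm1$.

Let $\mathcal H$ be the space of even functions in $H_0^1(-1,1)$, with squared norm $\|\phi'\|^2+\alpha^2\|\phi\|^2$. The Stokes operator $A_0=G\Delta_\alpha^2$ is defined on $\mathcal H$ by the form $-\|\Delta_\alpha\phi\|^2$ on $\mathcal H\cap H_0^2$. It is self-adjoint and negative, and has compact resolvent. For an even profile $V$, the operator
\[
T_V\phi=-G\big(V\Delta_\alpha\phi-V''\phi\big)
\]
is bounded on $\mathcal H$, with norm at most $C\|V\|_{H^2}$. Equation \eqref{lin} reads
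\begin{equation}\label{abstract}
\omega\pa_\tau\phi=\big(A_0+isT_{V(\tau)}\big)\phi,\qquad s=\alpha/\nu .
\end{equation}
For $\sigma\in\mathbb C$ we put $A(\sigma)=A_0+\sigma T_{u_p}$. The eigenvalue problem $A(\sigma)\phi=\lambda\phi$ is the Orr--Sommerfeld problem
\begin{equation}\label{OS}
\lambda w=\Delta_\alpha w-\sigma(u_pw+2\phi),\qquad w=\Delta_\alpha\phi,\qquad \phi\text{ even},\quad\phi(1)=\phi'(1)=0 .
\end{equation}
Physical flows have $\sigma\in i\mathbb R$. For $\Re\sigma\ge0$ and $\sigma\ne0$ we use the scaled quantities
\begin{equation}\label{scaled}
p=(2\sigma)^{1/3}=\delta^{-1}e^{i\beta},\qquad|\beta|\le\frac\pi6,\qquad k=\frac2{15}\alpha^2p,\qquad\xi=\frac\lambda{p^2}.
\end{equation}

\section{Main ideas and sketch of proof}
\subsection{The quasi-steady strategy and its difficulty}
As $\omega\to0$, the generator in \eqref{abstract} tends to $A(isf(\tau))$. Suppose that one simple eigenvalue had the largest real part at every $\tau$. Then the leading Floquet exponent would be its average. This is the adiabatic principle for the least dissipative eigenvalue; see Nenciu--Rasche \cite{NR}.

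The T--S eigenvalue is not expected to have this property. It is unstable only when $|\sigma|$ exceeds a multiple of $\alpha^{-6}$. Well below that level it is damped at a rate of order $|\sigma|^{2/3}$, while the classical center modes are damped only at a rate of order $|\sigma|^{1/2}$. At each reversal the T--S component thus falls behind other components by a factor exponentially small in $1/\omega$. Upper bounds on the coupling between modes cannot then exclude cancellation.

\subsection{Complex time}
The Floquet multipliers do not change when the period is deformed into the complex plane. We use the curve
\begin{equation}\label{curve}
\gamma(\theta)=\theta-i\eta f'(\theta),\qquad s=K\alpha^{-6},\qquad s\eta=\Lambda\alpha^{-4},
\end{equation}
where $\Lambda$ and then $K$ are chosen large. Along $\gamma$, an eigenvalue $\lambda$ produces growth at the rate $\Re(\gamma'\lambda)$.

For a mode whose speed is $m$ times the centerline speed, the deformation changes this rate by about $-m\Lambda\alpha^{-4}(ff')'$. Near a reversal we have $(ff')'>0$, so the modes carried by the core of the flow are strongly damped. The wall modes have $m\approx0$ and are hardly affected. Where $(ff')'\le0$ the flow is far from reversal, and the T--S growth, of order $K^{1/2}\alpha^{-4}$, outweighs the change.

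Paths in complex time that make one mode dominant are a known device of quantum adiabatic theory; see Joye--Kunz--Pfister \cite{JKP}. Here the path has to be closed, and the instability itself pays for closing it.

\subsection{The reduced dispersion relation}
Along $\gamma$ the parameter $\sigma$ is complex, and we have to control the whole spectrum. For the wall modes we take from \cite{LWZ} the plan of building a slow and a fast mode with solution operators that preserve the conditions at the centerline. The eigenvalue problem then becomes a $2\times2$ determinant at the wall. The use of the Scorer function, and of a complex path that avoids the critical point, is also suggested by \cite{LWZ}. We carry out the entire iteration on such a path, where the Airy operator is coercive.

The determinant converges to $D_k$, which is the classical lower-branch dispersion function \cite{Lin}. We must show that the T--S root of $D_k$ dominates all its other roots, including in the range where it is damped. The eigenvalues that are not wall modes are controlled by an enstrophy identity.

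\subsection{Organization of the paper}
Section \ref{sec-airy} counts the roots of $D_k$. Section \ref{sec-iter} sets up the iteration, and Section \ref{sec-modes} constructs the two modes. Section \ref{sec-disp} locates the eigenvalues of $A(\sigma)$. Section \ref{sec-floquet} contains the adiabatic argument and the proofs of the theorems.

\section{The Airy dispersion function}\label{sec-airy}
\subsection{Properties of the Airy functions}
The facts quoted in this subsection can be found in \cite[Chapters 9 and 10]{NIST}. We have $a_1=1.01879\ldots$ and $a_2=3.24819\ldots$. The zeros of $\Ai$ are real, and the largest is $-2.338\ldots$. As $\xi\to\infty$ in a closed subsector of $|\arg\xi|<\pi$,
\begin{equation}\label{asym}
\frac{\Ai'}{\Ai}=-\xi^{1/2}(1+o(1)),\qquad \frac{I}{\Ai}=\xi^{-1/2}(1+o(1)),\qquad\frac{\Ai'}{I}=-\xi-\xi^{-1/2}+O(|\xi|^{-2}).
\end{equation}
The sector $\Sigma=\{|\arg(\xi+2)|\le5\pi/6\}$ contains no zero of $\Ai$ and is invariant under positive translations. Integrating $\Ai'/\Ai$ along horizontal lines gives
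\begin{equation}\label{decay}
|\Ai(\xi+Y)|+\langle\xi\rangle^{-1/2}|\Ai'(\xi+Y)|\le C|\Ai(\xi)|e^{-c\langle\xi\rangle^{1/2}Y},\qquad\xi\in\Sigma,\ Y\ge0 .
\end{equation}
The Scorer function $\Hi$ satisfies
\begin{equation}\label{scorer}
\pi\Hi(\xi)=\int_0^\infty e^{\xi u-u^3/3}\,du,\qquad I=1-\pi(\Ai\,\Hi'-\Ai'\,\Hi).
\end{equation}

We also need explicit error bounds. For $|\arg z|\le\pi/2$ and $Z=\frac23z^{3/2}$, the integral representations of the Bessel functions $K_{1/3}$ and $K_{2/3}$ give
\[
\Ai(z)=\frac{e^{-Z}}{2\sqrt\pi z^{1/4}}E_{-1/6},\qquad\Ai'(z)=-\frac{z^{1/4}e^{-Z}}{2\sqrt\pi}E_{1/6},
\]
where
\[
E_b=\frac1{\Gamma(b+1)}\int_0^\infty e^{-u}u^b\Big(1+\frac u{2Z}\Big)^bdu .
\]
Since $|1+u/2Z|\ge2^{-1/2}$ for all $u\ge0$, we get
\begin{equation}\label{Eb}
|E_b-1|\le\frac{|b|(b+1)2^{(1-b)/2}}{2|Z|}\le\frac{0.13}{|Z|},\qquad b=\pm\frac16 .
\end{equation}

\subsection{A line free of roots}
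Let $\mathbb P=\{\Re(e^{i\pi/3}(\xi+a_1))\ge0\}$. Its boundary consists of the points $\xi=-v$ with $v=a_1+te^{i\pi/6}$ and $t\in\mathbb R$. For $t\ne0$ put
\[
Q(t)=e^{i\pi/6}\,\frac{I(-v)}{\Ai'(-v)} .
\]

\begin{lemma}\label{lem-line}
For every real $t\ne0$, the number $Q(t)$ does not belong to $(0,\infty)$.
\end{lemma}
\begin{proof}
\textbf{Case 1: $t\le-2$.} Here $0<\arg\xi<\pi/2$. Let $H=-\pa_Y^2+Y$ on $Y>0$, with the Neumann condition. The kernel of $(H+\xi)^{-1}$ at $(0,Y)$ is $-\Ai(\xi+Y)/\Ai'(\xi)$. Hence
\[
-\frac{I(\xi)}{\Ai'(\xi)}=\int_0^\infty e^{-\xi u}\rho(u)\,du,\qquad\rho(u)=(e^{-uH}1)(0).
\]
By the maximum principle $\rho$ is nonnegative and nonincreasing, with $\rho(0)=1$. Therefore
\[
-\xi\,\frac{I(\xi)}{\Ai'(\xi)}=1+\int_0^\infty e^{-\xi u}\,d\rho(u)
\]
has positive real part. It follows that $\arg(-I/\Ai')\in(-\pi,\pi/2)$. If $Q(t)$ were positive, this argument would be $5\pi/6$.

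\textbf{Case 2: $0<|t|\le2.2$.} On the circles centered at $0$ through the zeros of $\Ai$, the standard asymptotics give $I/\Ai'=O(|\xi|^{-1/4})$. By the residue theorem,
\[
-\frac{I(\xi)}{\Ai'(\xi)}=\sum_{n\ge1}\frac{R_n}{\xi+a_n},\qquad R_n=\frac{I(-a_n)}{a_n\Ai(-a_n)} .
\]
The terms are $O(n^{-7/6})$. By \eqref{scorer},
\[
R_n=(-1)^{n-1}\rho_n-\frac{\pi\Hi'(-a_n)}{a_n}<(-1)^{n-1}\rho_n,\qquad\rho_n=\frac1{a_n|\Ai(-a_n)|}.
\]
The function $x\Ai(-x)^2+\Ai'(-x)^2$ has derivative $\Ai(-x)^2$. Thus $a_n\Ai(-a_n)^2$ increases with $n$, and $\rho_n$ decreases.

Put $y_n=a_n-a_1$. Then $Q(t)=\sum_nR_n/(t-y_ne^{-i\pi/6})$. The first term is real, so
\[
2\Im Q(t)=-\sum_{n\ge2}\frac{R_n}{y_n+t^2/y_n-\sqrt3\,t}>\sum_{n\ge2}\frac{(-1)^n\rho_n}{y_n+t^2/y_n-\sqrt3\,t}.
\]
The denominators are positive. They increase with $n$, because $y_n\ge y_2>2.2\ge|t|$. The last series is therefore alternating with decreasing terms, and $\Im Q(t)>0$.

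\textbf{Case 3: $t\ge2.2$.} Write $v=me^{i\chi}$ and $\zeta=\frac23v^{3/2}$. Then $0<\chi<\pi/6$ and
\begin{equation}\label{derivs}
0<m'\le1,\qquad\chi'=\frac{a_1}{2m^2},\qquad\zeta'=m^{1/2}e^{i(\pi/6+\chi/2)} .
\end{equation}
In particular $m$, $\chi$ and $\Im\zeta$ increase with $t$. Apply \eqref{Eb} to the identity
\[
\Ai(-v)=e^{i\pi/3}\Ai(ve^{i\pi/3})+e^{-i\pi/3}\Ai(ve^{-i\pi/3})
\]
and to its derivative. This gives
\[
\Ai(-v)=\frac{e^{i\pi/4-i\zeta}}{2\sqrt\pi\,v^{1/4}}(1+\epsilon_0),\qquad\Ai'(-v)=\frac{v^{1/4}e^{3i\pi/4-i\zeta}}{2\sqrt\pi}(1+\epsilon_1),
\]
where
\[
|\epsilon_0|,|\epsilon_1|\le\epsilon:=\frac{0.13}{|\zeta|}+e^{-2\Im\zeta}\Big(1+\frac{0.13}{|\zeta|}\Big).
\]
Define
\[
\epsilon_*=\frac\epsilon{1-\epsilon},\qquad\Theta=\Re\zeta-\frac{7\pi}{12}-\frac\chi4,\qquad J=2\sqrt\pi\,m^{9/4}e^{-\Im\zeta}.
\]
By \eqref{derivs}, $\epsilon_*$ decreases and $\Theta$ increases. We need these elementary functions at two points only. Their rounded values are
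\[
\begin{array}{c|cccccc}
t&m&\chi&\zeta&\Theta&\epsilon_*&J\\\hline
2.2&3.124&0.360&3.158+1.892\,i&1.235&0.0625&\\
3.4&4.312&0.4052&4.901+3.409\,i&2.967&0.0234&3.141
\end{array}
\]

By \eqref{scorer} we have $Q=Q_1+Q_2$, with
\[
Q_1=\frac{e^{i\pi/6}}{\Ai'(-v)},\qquad Q_2=e^{i\pi/6}\Big(\pi\Hi(-v)-\pi\Hi'(-v)\frac{\Ai(-v)}{\Ai'(-v)}\Big).
\]
Since $m^{5/2}Q_1=Je^{i\Theta}/(1+\epsilon_1)$,
\begin{equation}\label{Q1}
m^{5/2}\Im Q_1\ge J(\sin\Theta-\epsilon_*).
\end{equation}
In the integral \eqref{scorer}, rotate the path to $\arg u=-\chi$, where $\Re u^3\ge0$. Taylor's formula for $e^{-u^3/3}$ then gives
\[
|\pi\Hi(-v)-v^{-1}+2v^{-4}|\le40m^{-7},\qquad|\pi\Hi'(-v)-v^{-2}|\le8m^{-5}.
\]
Also $-\Ai(-v)/\Ai'(-v)=iv^{-1/2}(1+\epsilon_2)$ with $|\epsilon_2|\le2\epsilon_*$. Hence
\begin{equation}\label{Q2}
\begin{aligned}
m^{5/2}\Im Q_2\ge{}&\frac{a_1}2m^{1/2}+\sin\Big(\frac{2\pi}3-\frac{5\chi}2\Big)+2m^{-3/2}\sin\Big(4\chi-\frac\pi6\Big)\\
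&-2\epsilon_*-40m^{-9/2}-8(1+2\epsilon_*)m^{-3}.
\end{aligned}
\end{equation}
The first sine is at least $2^{-1/2}$, and the second is positive.

Suppose $2.2\le t\le3.4$. Then $1.23\le\Theta\le2.97$, so $\sin\Theta>0.17>\epsilon_*$ and $\Im Q_1>0$. The right side of \eqref{Q2} is at least
\[
0.89+0.70-0.13-0.24-0.30>0 .
\]
Thus $\Im Q>0$.

Suppose $t\ge3.4$. The third term of \eqref{Q2} is at least $1.7m^{-3/2}$. The last two terms have total size at most $1.5m^{-3/2}$. Therefore
\[
m^{5/2}\Im Q_2\ge1.057+0.707-0.048>1.7 .
\]
Next, $0.726\le\pi/6+\chi/2\le\pi/4$, so \eqref{derivs} gives
\[
-\frac{d\log J}{d\Theta}\ge\frac{\sin0.726-\frac94m^{-3/2}}{\cos0.726}\ge0.55 .
\]
Hence $J\le3.15$, and $J\le3.15\,e^{-0.55(\Theta-\pi)}$ when $\Theta\ge\pi$. The maximum of $e^{-0.55x}\sin x$ on $x\ge0$ is attained at $x=\arctan(1/0.55)$ and is less than $0.49$. By \eqref{Q1},
\[
m^{5/2}\Im Q_1\ge-3.15\,(0.49+0.024)>-1.62 .
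\]
So $\Im Q>0$ in this range too.
\end{proof}

\subsection{The dominant root}
\begin{lemma}\label{lem-root}
Let $\kappa\ge0$ and $k=\kappa e^{i\pi/6}$. Then $D_k$ has exactly one zero $\xi(\kappa)$ in $\mathbb P$, counted with multiplicity. It depends continuously on $\kappa$, we have $\xi(0)=-a_1$, and
\[
\Re\big(e^{i\pi/3}\xi(\kappa)\big)=(2\kappa)^{-1/2}+O(\kappa^{-2})\qquad\text{as }\kappa\to\infty .
\]
\end{lemma}
\begin{proof}
Since $\mathbb P\subset\Sigma$, \eqref{asym} shows that the zeros in $\mathbb P$ stay bounded when $\kappa$ is bounded. For $\kappa>0$ there is no zero on $\pa\mathbb P$. Indeed $I(-a_1)>0$, and a zero with $t\ne0$ would give $Q(t)=1/\kappa$, which Lemma \ref{lem-line} excludes. So the number of zeros in $\mathbb P$ is the same for all $\kappa>0$.

The only zero of $D_0=\Ai'$ in $\mathbb P$ is the simple zero $-a_1$. By Hurwitz's theorem the number is therefore at most one. For large $\kappa$, \eqref{asym} and Rouch\'e's theorem on the disc $|\xi+k|\le1$ give a zero
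\[
\xi=-\kappa e^{i\pi/6}-\kappa^{-1/2}e^{5i\pi/12}+O(\kappa^{-2}).
\]
It lies in $\mathbb P$ and has the stated expansion. Continuity follows from uniqueness and local boundedness.
\end{proof}

\section{The Airy iteration on a complex path}\label{sec-iter}
In Sections \ref{sec-iter} and \ref{sec-modes} we use the variable $z=1-y$, and a prime means $d/dz$. The wall is at $z=0$, the centerline is at $z=1$, and $u_p=z(2-z)$. We assume that $\Re\sigma\ge0$, that $0<\alpha\le1$, and that $\delta$ is small. The eigenvalue parameter lies in the \emph{wall region}
\begin{equation}\label{region}
\mathbb W=\big\{\lambda:\ |\lambda|\le c_0|\sigma|,\ \ \Re(\lambda+2p^2)\ge0\big\}.
\end{equation}
For such $\lambda$ we have $\xi\in\Sigma$.

The solutions of the differential equation in \eqref{OS} are entire, so we may construct them along any path from $z=0$ to $z=1$. Let $\mathcal C$ be the polygon with vertices $0$, $r_1e^{-i\beta}$ and $1$. Let $r$ be the arclength from $0$, put $W=r+\delta$, and let $\|\cdot\|$ be the norm of $L^2(\mathcal C,dr)$. Define
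\[
\mathcal Aw=\sigma^{-1}\big(-w''+(\lambda+\alpha^2)w\big)+u_pw,\qquad\mathcal O\phi=\mathcal A\Delta_\alpha\phi+2\phi .
\]
The differential equation in \eqref{OS} is $\mathcal O\phi=0$.

\subsection{The Airy equation}
\begin{lemma}\label{lem-airy}
There are absolute constants $r_1,c_0\in(0,\frac1{10})$ and $C$ with the following property. Let $N\ge0$, let $\delta$ be small depending on $N$, and let $\lambda\in\mathbb W$. For $F\in L^2(\mathcal C)$, the problem
\[
\mathcal Aw=F,\qquad w(0)=0,\qquad w'(1)=0
\]
has a unique solution $w=\mathcal A^{-1}F$. It is holomorphic in $\lambda$, and
\[
\|e^{Nr}Ww\|\le C\|e^{Nr}F\| .
\]
\end{lemma}
\begin{proof}
The weak form of the problem is $b(w,v)=\sigma\int_{\mathcal C}Fv\,dz$ for all $v\in H^1$ with $v(0)=0$, where
\[
b(w,v)=\int_{\mathcal C}\big(w'v'+(\sigma u_p+\lambda+\alpha^2)wv\big)\,dz .
\]
Let $\psi(r)$ be equal to $\beta$ for $r\le r_1/2$, equal to $-\beta$ for $r\ge r_1$, and linear in between. We claim that
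\begin{equation}\label{coercive}
\Re b(w,e^{i\psi}\bar w)\ge c\big(\|w_r\|^2+\delta^{-3}\|W^{1/2}w\|^2\big).
\end{equation}
The terms containing $\psi_r$ or $\alpha^2$ are $O(\|w\|\|w_r\|+\|w\|^2)$. They can be absorbed, since $\delta^{-3}W\ge\delta^{-2}$. On the first side of $\mathcal C$, the rest of the integrand with respect to $dr$ is
\[
e^{i(\psi+\beta)}\Big(|w_r|^2+\delta^{-3}r\big(1-\tfrac z2\big)|w|^2\Big)+e^{i(\psi-\beta)}\lambda|w|^2 .
\]
For $r\le r_1/2$, by \eqref{region}, its real part is at least
\[
\cos2\beta\,\big(|w_r|^2+(1-r_1)\delta^{-3}r|w|^2-2\delta^{-2}|w|^2\big).
\]
The lowest Dirichlet eigenvalue of $-\pa_Y^2+Y$ on the half-line is $2.338\ldots$. Hence, for small $\delta$,
\[
\int_0^{r_1/2}\big(|w_r|^2+\delta^{-3}r|w|^2\big)\,dr\ge2.3\,\delta^{-2}\int_0^{r_1/2}|w|^2\,dr .
\]
Since $\cos2\beta\ge\frac12$ and $1-r_1>2/2.3$, this gives the part of \eqref{coercive} with $r\le r_1/2$.

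On the second side, $\arg dz=O(r_1)$. Moreover $u_p=1-(1-z)^2$ runs along the straight segment from $u_p(r_1e^{-i\beta})$ to $1$. So $\arg u_p$ lies between $-\beta$ and $0$, up to $O(r_1)$. It follows that, for all $r\ge r_1/2$, the coefficients of $|w_r|^2$ and of $|\sigma u_p||w|^2$ have arguments of size at most $\pi/3+O(r_1)$. We fix $r_1$ so small that this is below $2\pi/5$. As $|u_p|\ge cr_1$ for $r\ge r_1/2$, we can then fix $c_0$ so small that the term with $\lambda$ is absorbed. This proves \eqref{coercive}. Existence, uniqueness and holomorphy follow from the Lax--Milgram lemma.

Now let $h=(r+L\delta)^{1/2}e^{Nr}$, so that $|h_r|/h\le(2L\delta)^{-1}+N$. If $L$ is a large absolute constant and $\delta$ is small, then
\[
b(w,e^{i\psi}h^2\bar w)-b(hw,e^{i\psi}h\bar w)
\]
is bounded by half of the right side of \eqref{coercive} for the function $hw$. Since $|\sigma|=\delta^{-3}/2$, we obtain $\|W^{1/2}hw\|\le C\|W^{-1/2}hF\|$. This is the stated estimate.
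\end{proof}

\subsection{The non-homogeneous Orr--Sommerfeld equation}
Define
\[
(\mathcal Vw)(z)=\int_z^1\frac{\sinh\alpha(\tilde z-z)}{\alpha}\,w(\tilde z)\,d\tilde z .
\]
The function $\phi=\mathcal Vw$ solves $\Delta_\alpha\phi=w$, with $\phi(1)=\phi'(1)=0$.

\begin{lemma}\label{lem-solver}
Let $\delta$ be small and $\lambda\in\mathbb W$. There is a linear operator $\mathcal S$, holomorphic in $\lambda$, such that $\phi=\mathcal SF$ and $w=\Delta_\alpha\phi$ satisfy
\[
\mathcal O\phi=F,\qquad\phi(1)=\phi'(1)=w'(1)=0,\qquad w(0)=0,
\]
and
\[
\|Ww\|+\|\phi\|_{L^\infty}+\delta^{1/2}\|w\|_{L^1}+\delta^{1/2}|\phi'(0)|\le C\|F\| .
\]
\end{lemma}
\begin{proof}
The kernel of $\mathcal V$ is bounded by $C(\tilde r-r)\le CW(\tilde r)$ for $\tilde r\ge r$. By Young's inequality,
\[
\|e^{Nr}\mathcal Vw\|\le CN^{-1}\|e^{Nr}Ww\| .
\]
By Lemma \ref{lem-airy} we can fix $N$ so that $2\mathcal V\mathcal A^{-1}$ has norm at most $\frac12$ for the weight $e^{Nr}$. Put
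\[
w=\mathcal A^{-1}\sum_{j\ge0}(-2\mathcal V\mathcal A^{-1})^jF,\qquad\phi=\mathcal Vw .
\]
Then $\mathcal Aw+2\phi=F$ and $\|Ww\|\le C\|F\|$. The other bounds follow from the formula for $\mathcal V$ and from $\|W^{-1}\|\le C\delta^{-1/2}$.
\end{proof}

\section{Slow and fast modes}\label{sec-modes}
We now assume in addition that $|k|$ is bounded, that is, $\alpha^2=O(\delta)$. Constants may depend on this bound. A solution of $\mathcal O\phi=0$ on $\mathcal C$ with $\phi'(1)=(\Delta_\alpha\phi)'(1)=0$ is the restriction of an entire solution that is even in $y$. We call it an even solution.

\subsection{The slow mode}
\begin{lemma}\label{lem-slow}
There is an even solution $\Phi_s$, holomorphic in $\lambda\in\mathbb W$, with $\Phi_s(1)\ne0$ and
\[
\Phi_s(0)=\frac{2\xi}p+\alpha^2j,\qquad\Phi_s'(0)=2+O(\delta^{1/2}),\qquad|j|\le C .
\]
For bounded $\xi$ we have $j=\frac4{15}+O(\delta^{1/2})$.
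\end{lemma}
\begin{proof}
Let $\phi_0=u_p+\lambda/\sigma=u_p+2\xi/p$. A direct computation gives $\mathcal O\phi_0=-\alpha^2F$, where
\[
F=\phi_0^2+\sigma^{-1}(4+\alpha^2\phi_0).
\]
Put $\phi=\mathcal SF$, $\Phi_s=\phi_0+\alpha^2\phi$ and $j=\phi(0)$. Since $\|F\|\le C$, Lemma \ref{lem-solver} gives everything except the value of $j$.

Let $\xi$ be bounded and let $w=\Delta_\alpha\phi$. Integrate $\mathcal O\phi=F$ along $\mathcal C$, using $u_p\phi''+2\phi=(u_p\phi'-u_p'\phi)'$. We get
\[
2j=\int_{\mathcal C}F\,dz-\frac{w'(0)}\sigma-\frac{\lambda+\alpha^2}\sigma\int_{\mathcal C}w\,dz+\alpha^2\int_{\mathcal C}u_p\phi\,dz .
\]
The first term is $\frac8{15}+O(\delta)$, and the last two are $O(\delta^{1/2})$. On $0<r<\delta$ we have $\|w\|_{L^2}\le C\delta^{-1}$, and the equation gives $\|w''\|_{L^2}\le C\delta^{-3}$. Interpolation on this interval yields $|w'(0)|\le C\delta^{-5/2}$. So the second term is $O(\delta^{1/2})$ as well.
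\end{proof}

\subsection{The fast mode}
Put $d=\delta\langle\xi\rangle^{-1/2}$ and
\[
M(\xi)=\int_0^\infty Y\Ai(\xi+Y)\,dY=-\Ai'(\xi)-\xi I(\xi).
\]

\begin{lemma}\label{lem-fast}
There is an even solution $\Phi_f$, holomorphic in $\lambda\in\mathbb W$, with $\Phi_f(1)=0$, $\Delta_\alpha\Phi_f(0)=1$ and
\[
\Phi_f(0)=\frac{M(\xi)}{p^2\Ai(\xi)}+O(d^{5/2}),\qquad\Phi_f'(0)=-\frac{I(\xi)}{p\,\Ai(\xi)}+O(d^2).
\]
\end{lemma}
\begin{proof}
Let $\chi_0(r)$ be a smooth cutoff, equal to $1$ for $r\le r_1/2$ and supported in $r<r_1$. On its support $pz=r/\delta$ is real. Put
\[
w_0=\chi_0\,\frac{\Ai(\xi+pz)}{\Ai(\xi)},\qquad\phi_0=\mathcal Vw_0 .
\]
By \eqref{decay}, we have $|w_0|\le Ce^{-cr/d}$ and $|\phi_0|\le Cd^2e^{-cr/d}$.

Where $\chi_0=1$, Airy's equation gives $\mathcal Aw_0=(\alpha^2/\sigma-z^2)w_0$. The terms produced by the cutoff are exponentially small in $1/d$. Also $|\sigma|^{-1}\le Cd^2$, because $|\lambda|\le c_0|\sigma|$. Hence $|\mathcal O\phi_0|\le Cd^2e^{-cr/d}$, and $\|\mathcal O\phi_0\|\le Cd^{5/2}$.

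Set $\Phi_f=\phi_0-\mathcal S\mathcal O\phi_0$. By Lemma \ref{lem-solver}, the correction changes the wall value by $O(d^{5/2})$. It changes the wall derivative by $O(\delta^{-1/2}d^{5/2})$, which is $O(d^2)$. Finally,
\[
\phi_0(0)=\int_{\mathcal C}zw_0\,dz+O(d^4),\qquad\phi_0'(0)=-\int_{\mathcal C}w_0\,dz+O(d^3),
\]
and these integrals give the stated leading terms.
\end{proof}

\section{Dispersion relation}\label{sec-disp}
In this section we consider a sequence of parameters $(\alpha,\sigma)$ such that
\begin{equation}\label{seq}
\Re\sigma\ge0,\qquad\delta\to0,\qquad\beta\to\beta_\infty,\qquad k\to k_\infty\in\mathbb C .
\end{equation}

\subsection{Eigenvalues in the wall region}
\begin{lemma}\label{lem-wall}
Assume \eqref{seq}.
\begin{enumerate}
\item If $\lambda\in\mathbb W$ is an eigenvalue of $A(\sigma)$ for each member of the sequence, then $\xi=\lambda/p^2$ is bounded, and all its limit points are zeros of $D_{k_\infty}$.
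\item Let $\xi_*$ be a simple zero of $D_{k_\infty}$ with $\Re(e^{2i\beta_\infty}(\xi_*+2))>0$. Then every sufficiently small fixed disc around $\xi_*$ eventually contains exactly one point $\lambda/p^2$ with $\lambda$ an eigenvalue of $A(\sigma)$. This eigenvalue is algebraically simple.
\end{enumerate}
\end{lemma}
\begin{proof}
The even solutions form a space of dimension two. The functions $\Phi_s$ and $\Phi_f$ are a basis, since $\Phi_f$ is nonzero and vanishes at the centerline, while $\Phi_s$ does not vanish there. The eigenvalues in $\mathbb W$ are therefore the zeros of
\[
E=\big(\Phi_s\Phi_f'-\Phi_s'\Phi_f\big)\big|_{z=0}.
\]
As for any characteristic determinant, the order of a zero is the algebraic multiplicity of the eigenvalue \cite[Chapter I]{Naimark}.

Let $|\xi|$ exceed a large constant. Lemmas \ref{lem-slow} and \ref{lem-fast}, together with \eqref{asym} and \eqref{decay}, give
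\[
|\Phi_s(0)|\ge\delta|\xi|,\qquad|\Phi_f'(0)|\ge cd,\qquad|\Phi_s'(0)\Phi_f(0)|\le Cd^2 .
\]
Hence $|E|\ge d(c\delta|\xi|-Cd)>0$.

For bounded $\xi$, the same two lemmas give
\[
\tfrac12p^2\Ai(\xi)E=-(\xi+k)I(\xi)-M(\xi)+O(\delta^{1/2})=D_k(\xi)+O(\delta^{1/2}).
\]
This proves (1). Assertion (2) follows by Rouch\'e's theorem.
\end{proof}

\subsection{The remaining eigenvalues}
We return to the real variable $y\in(0,1)$ and to the norm of $L^2(0,1)$. The next proof starts from the orthogonality of the vorticity to $\cosh\alpha y$. Related identities are used in \cite{AH}.

\begin{lemma}\label{lem-core}
Assume \eqref{seq}. Let $\lambda$ be an eigenvalue of $A(\sigma)$ with $|\lambda|\ge c_0|\sigma|$ and $\Re\lambda\ge-|\lambda|/2$. Then there are $m_0\ge0$ and $m_1\in[0,1]$ such that
\[
\lambda=-m_0-m_1\sigma+O(\delta^{-5/4}).
\]
\end{lemma}
\begin{proof}
Let $B=u_p+2G$, acting on even functions. Then \eqref{OS} reads $\lambda w=\Delta_\alpha w-\sigma Bw$. The operator $B$ is self-adjoint and $B\le1$.

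We also have $B\ge0$. Since $G$ increases with $\alpha$, it is enough to check this for $\alpha=0$. With $\varphi=Gw$,
\[
\langle Bw,w\rangle=\int(1-y^2)|\varphi''|^2-2\int|\varphi'|^2 .
\]
This is nonnegative, because $\varphi'$ is odd and the first nonzero Legendre eigenvalue is $2$.

Let $h=\cosh\alpha y$, and put $\ell(w)=w'(1)-\alpha\tanh\alpha\,w(1)$. The no-slip conditions give $\langle w,h\rangle=0$. Pairing the equation with $h$, we obtain
\[
\ell(w)\cosh\alpha=\sigma\langle w,Bh\rangle .
\]
For $\alpha=0$ we have $Bh=0$, so in general $\|Bh\|\le C\alpha^2$. Thus $|\ell(w)|\le C\alpha^2|\sigma|\|w\|$.

We remove this boundary value by a boundary layer. Let $q=(\lambda+\alpha^2)^{1/2}$, so that $\Re q\ge c|q|\ge c|\sigma|^{1/2}$. Put
\[
w_b=\frac{\cosh qy}{q\sinh q-\alpha\tanh\alpha\cosh q}.
\]
Then $\Delta_\alpha w_b=\lambda w_b$, $\ell(w_b)=1$, and $|w_b|\le C|q|^{-1}e^{-c|q|(1-y)}$. Both $u_p$ and the kernel of $G$ vanish at the wall. Therefore
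\[
\|w_b\|\le C|\sigma|^{-3/4},\qquad\|Bw_b\|\le C|\sigma|^{-5/4}.
\]
Let $v=w-\ell(w)w_b$. Since $\alpha^2|\sigma|^{1/4}\to0$, we have $\|w\|\le2\|v\|$. Moreover $\ell(v)=0$, and
\[
\|(\lambda-\Delta_\alpha+\sigma B)v\|=|\sigma\ell(w)|\,\|Bw_b\|\le C\alpha^2|\sigma|^{3/4}\|v\|\le C\delta^{-5/4}\|v\| .
\]
The condition $\ell(v)=0$ gives $-\langle\Delta_\alpha v,v\rangle=\int h^2|(v/h)'|^2\ge0$. Taking the inner product with $v/\|v\|^2$ proves the lemma.
\end{proof}

\section{Floquet instability}\label{sec-floquet}
\subsection{The evolution in complex time}
In this subsection and the next, $\nu$ and $\alpha$ are fixed. Write $f=\sum f_ne^{in\tau}$. The solution of \eqref{laminar} is
\[
V=f(\tau)u_p-\omega\sum_ninf_ne^{in\tau}(in\omega-\pa_y^2)^{-1}u_p,
\]
where the inverses have Dirichlet conditions. These inverses are uniformly bounded from $L^2$ to $H^2$. Hence $V$ is holomorphic in a strip $S$ around the real $\tau$-axis that depends only on $f$. Moreover $V=fu_p+O(\omega)$ in $H^2$, uniformly on $S$.

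Let $\tau_1,\tau_2\in S$ with $\Re(\tau_2-\tau_1)>0$. Let $\mathcal U(\tau_2,\tau_1)$ be the propagator of \eqref{abstract} along the segment from $\tau_1$ to $\tau_2$. It is given by the Dyson series built from the bounded operators $isT_V$ and from $e^{hA_0}$, which is compact, holomorphic and contractive for $\Re h>0$. So $\mathcal U$ is compact and is holomorphic in $(\tau_2,\tau_1)$. The identity
\[
\mathcal U(\tau_3,\tau_2)\,\mathcal U(\tau_2,\tau_1)=\mathcal U(\tau_3,\tau_1)
\]
holds for real times. By analytic continuation it holds whenever $\Re\tau_1<\Re\tau_2<\Re\tau_3$.

If $0<\Re(\tau'-\tau)<2\pi$, the operators $\mathcal U(\tau+2\pi,\tau)$ and $\mathcal U(\tau'+2\pi,\tau')$ are products of the same two factors in opposite orders. They have the same nonzero spectrum. Therefore $\mathcal U(\tau+2\pi,\tau)$ has spectral radius $\mathbf r$ for every $\tau\in S$.

\subsection{An adiabatic lemma}
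We prove the form of the adiabatic principle that we need by a standard cone argument.

\begin{lemma}\label{lem-adiabatic}
Let $\gamma$ be a smooth curve in $S$ with $\Re\gamma(\theta)=\theta$ and $\gamma(\theta+2\pi)=\gamma(\theta)+2\pi$. Put $A_\theta=A(isf(\gamma(\theta)))$. Suppose that each $A_\theta$ has an algebraically simple eigenvalue $\lambda_*(\theta)$ such that
\begin{equation}\label{dom}
\Re\big(\gamma'(\theta)\lambda\big)<\Re\big(\gamma'(\theta)\lambda_*(\theta)\big)
\end{equation}
for all its other eigenvalues $\lambda$. Then $\lambda_*$ is continuous, and
\[
\lim_{\omega\to0}\omega\log\mathbf r=\int_0^{2\pi}\Re\big(\gamma'\lambda_*\big)\,d\theta .
\]
\end{lemma}
\begin{proof}
The compact operator $e^{\gamma'A_\theta}$ is norm continuous in $\theta$. By \eqref{dom}, $e^{\gamma'\lambda_*}$ is its only eigenvalue of maximal modulus, and it is simple. Hence $\lambda_*$ and its spectral projection $\Pi(\theta)$ are continuous.

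For each $\theta$, the operator $e^{t\gamma'(A_\theta-\lambda_*)}-\Pi(\theta)$ tends to zero as $t\to\infty$. This family is multiplicative in $t$ and continuous in $\theta$, so the convergence is uniform in $\theta$. Given a small $\epsilon>0$, choose $T\ge1$ such that its norm is at most $\epsilon$ for all $t\ge T$.

For small $\omega$, divide $[0,2\pi]$ into $n$ intervals $[\theta_j,\theta_{j+1}]$ of equal length $\omega t$, with $t\in[T,2T]$. By Duhamel's formula,
\[
\mathcal U\big(\gamma(\theta_{j+1}),\gamma(\theta_j)\big)-e^{t\gamma'(\theta_j)A_{\theta_j}}\to0
\]
in norm as $\omega\to0$, uniformly in $j$. Put $\Pi_j=\Pi(\theta_j)$ and
\[
X_j=e^{-t\gamma'(\theta_j)\lambda_*(\theta_j)}\,\mathcal U\big(\gamma(\theta_{j+1}),\gamma(\theta_j)\big).
\]
For small $\omega$ we have $\|X_j-\Pi_j\|\le2\epsilon$ and $\|\Pi_{j+1}-\Pi_j\|\le\epsilon$. Introduce the norms $|\phi|_j=\max(\|\Pi_j\phi\|,\|(1-\Pi_j)\phi\|)$. Then
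\[
\|(1-\Pi_{j+1})X_j\phi\|+\|\Pi_{j+1}X_j\phi-\Pi_j\phi\|\le C\epsilon|\phi|_j,
\]
where $C$ depends only on $\max\|\Pi\|$.

It follows that $|X_j\phi|_{j+1}\le(1+C\epsilon)|\phi|_j$ for all $\phi$. It also follows that $X_j$ maps the cone $\{\|(1-\Pi_j)\phi\|\le\|\Pi_j\phi\|\}$ into the next such cone, and that $|X_j\phi|_{j+1}\ge(1-C\epsilon)|\phi|_j$ on the cone. Since $\Pi_n=\Pi_0$, these bounds can be iterated over any number of periods. The spectral radius of $X_{n-1}\cdots X_0$ therefore lies between $(1-C\epsilon)^n$ and $(1+C\epsilon)^n$. As $n\omega\le2\pi$,
\[
\Big|\omega\log\mathbf r-\sum_j\omega t\,\Re\big(\gamma'(\theta_j)\lambda_*(\theta_j)\big)\Big|\le C\epsilon .
\]
Let $\omega\to0$ and then $\epsilon\to0$.
\end{proof}

\subsection{Dominance along the curve}
The zeros of $f$ are simple, and $(ff')'=f'^2+ff''$. So there are $f_0\in(0,\max|f|)$ and $c_1>0$ such that
\[
(ff')'\ge c_1\quad\text{wherever }|f|\le f_0 .
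\]
The function $g$ is bounded below and tends to $+\infty$. We first fix $\Lambda>0$ so that
\begin{equation}\label{Lambda}
c_0c_1\Lambda>-\inf g .
\end{equation}
We then fix $K_0$ so that, for all $K\ge K_0$, we have $\bar g>0$ and
\begin{equation}\label{K0}
\inf_{K'\ge Kf_0}g(K')>\Lambda\|(ff')'\|_\infty,\qquad\Lambda K^{-2/3}\|f''\|_\infty\big(3\|f\|_\infty\big)^{1/3}\le\frac12 .
\end{equation}
Fix $K\ge K_0$ and let $\alpha=(K\nu)^{1/7}$, so that $s=\alpha/\nu=K\alpha^{-6}$. Let $\gamma$ be the curve \eqref{curve}. Since $\eta=\Lambda\alpha^2/K$, it lies in $S$ for small $\alpha$.

\begin{lemma}\label{lem-dom}
For all sufficiently small $\alpha$, the curve $\gamma$ satisfies the hypotheses of Lemma \ref{lem-adiabatic}. Moreover
\[
\alpha^4\Re\big(\gamma'(\theta)\lambda_*(\theta)\big)\to g\big(K|f(\theta)|\big)\qquad\text{as }\alpha\to0,
\]
uniformly in $\theta$.
\end{lemma}
\begin{proof}
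\textbf{Step 1: The parameters.} Let $\sigma=isf(\gamma(\theta))$. Since $f$ is real on the real axis, Taylor's formula gives
\begin{equation}\label{sigma}
\Re\sigma=\Lambda\alpha^{-4}f'^2\big(1+O(\eta^2)\big)\ge0,\qquad\Im\sigma=K\alpha^{-6}f+O(\alpha^{-2}).
\end{equation}
Also $\gamma'=1-i\eta f''$, so
\begin{equation}\label{tilt}
\alpha^4\Re(\gamma'\sigma)=\Lambda(ff')'+o(1).
\end{equation}
Because $f^2+f'^2>0$, we have $|\sigma|\ge c\alpha^{-4}$. Thus $\delta\to0$ uniformly in $\theta$.

By compactness, it suffices to take sequences $\alpha\to0$ and $\theta\to\theta_\infty$, and to prove the assertions along a subsequence. We may assume that $\beta\to\beta_\infty$. Put $K_\infty=K|f(\theta_\infty)|$. Then \eqref{seq} holds, with
\[
\alpha^4\delta^{-2}\to(2K_\infty)^{2/3},\qquad k_\infty=\kappa e^{i\beta_\infty},\qquad\kappa=\tfrac2{15}(2K_\infty)^{1/3}.
\]

\textbf{Step 2: The eigenvalue $\lambda_*$.} We choose a zero $\xi_*$ of $D_{k_\infty}$ as follows.
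\begin{itemize}
\item If $f(\theta_\infty)>0$, then $\beta_\infty=\pi/6$, and we take $\xi_*=\xi(\kappa)$.
\item If $f(\theta_\infty)<0$, then $\beta_\infty=-\pi/6$, and we take $\xi_*=\overline{\xi(\kappa)}$.
\item If $f(\theta_\infty)=0$, then $D_{k_\infty}=\Ai'$, and we take $\xi_*=-a_1$.
\end{itemize}
In each case $\xi_*$ is simple, and it is the only zero in the half-plane
\begin{equation}\label{halfplane}
\Re\big(e^{2i\beta_\infty}(\xi+a_1)\big)\ge0 .
\end{equation}
This follows from Lemma \ref{lem-root} in the first two cases. In the third it holds because the zeros of $\Ai'$ are real and simple.

Lemma \ref{lem-wall}(2) gives an algebraically simple eigenvalue $\lambda_*=p^2(\xi_*+o(1))$. It satisfies
\begin{equation}\label{star}
\delta^2\Re(\gamma'\lambda_*)\to\Re(e^{2i\beta_\infty}\xi_*)\ge-a_1\cos2\beta_\infty,\qquad\alpha^4\Re(\gamma'\lambda_*)\to g(K_\infty).
\end{equation}
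It remains to prove \eqref{dom}. Suppose that, along a subsequence, there is an eigenvalue $\lambda\ne\lambda_*$ with
\begin{equation}\label{contra}
\Re(\gamma'\lambda)\ge\Re(\gamma'\lambda_*).
\end{equation}

\textbf{Step 3: The case $|\lambda|\le c_0|\sigma|$.} We have $\delta^{-1}\le(3K\|f\|_\infty)^{1/3}\alpha^{-2}$. By the second condition in \eqref{K0},
\[
|(\gamma'-1)\lambda|\le\tfrac12\eta\|f''\|_\infty\delta^{-3}\le\tfrac14\delta^{-2}.
\]
Since $(2-a_1)\cos2\beta>0.49$, \eqref{star} and \eqref{contra} give $\Re(\lambda+2p^2)>0$. Thus $\lambda\in\mathbb W$.

By Lemma \ref{lem-wall}(1), a subsequence of $\lambda/p^2$ converges to a zero of $D_{k_\infty}$. By \eqref{star} and \eqref{contra} this zero lies in the half-plane \eqref{halfplane}, so it is $\xi_*$. This contradicts the uniqueness in Lemma \ref{lem-wall}(2).

\textbf{Step 4: The case $|\lambda|\ge c_0|\sigma|$.} Here $\Re(\gamma'\lambda)\ge-C\delta^{-2}=-o(|\lambda|)$ and $\gamma'\to1$. So Lemma \ref{lem-core} applies. Since $\Re\gamma'=1$, \eqref{contra} gives
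\begin{equation}\label{final}
m_0+m_1\Re(\gamma'\sigma)\le-\Re(\gamma'\lambda_*)+o(\delta^{-2}).
\end{equation}

Suppose $|f(\theta_\infty)|\ge f_0$. Multiply \eqref{final} by $\alpha^4$ and use \eqref{tilt} and \eqref{star}. In the limit we get $g(K_\infty)\le\Lambda\|(ff')'\|_\infty$. This contradicts \eqref{K0}.

Suppose $|f(\theta_\infty)|<f_0$. Then $\alpha^4\Re(\gamma'\sigma)\ge c_1\Lambda+o(1)>0$. By \eqref{final} and \eqref{star}, $m_0\le C\delta^{-2}=o(|\sigma|)$. Since $|\lambda|\ge c_0|\sigma|$, the formula in Lemma \ref{lem-core} forces $m_1\ge c_0+o(1)$. Multiplying \eqref{final} by $\alpha^4$ now gives $c_0c_1\Lambda\le-g(K_\infty)$. This contradicts \eqref{Lambda}.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{thm2}]
The choice of $K_0$ gives $\bar g>0$. Let $\nu$ be small and $\alpha=(K\nu)^{1/7}$. By Lemmas \ref{lem-adiabatic} and \ref{lem-dom},
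\[
\lim_{\omega\to0}\mu(\nu,\alpha,\omega)=\frac\nu{2\pi}\int_0^{2\pi}\Re(\gamma'\lambda_*)\,d\theta=\nu\alpha^{-4}\big(\bar g+o(1)\big).
\]
Finally, $\nu\alpha^{-4}=K^{-4/7}\nu^{3/7}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Theorem \ref{thm2} with $f=\cos\tau$ and $K=K_0$, and take $c=\frac12K^{-4/7}\bar g$. For small $\nu$, the limit of $\mu$ as $\omega\to0$ is strictly greater than $c\nu^{3/7}$. Hence $\mu\ge c\nu^{3/7}$ for all sufficiently small $\omega$.
\end{proof}

\end{document}
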